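\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}
\newcommand{\Us}{\mathcal U^{\mathrm{st}}}
\newcommand{\B}{\mathcal B}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ot}{\otimes}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\CT}{CT}
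\DeclareMathOperator{\lcm}{lcm}

\title{On flat quantum affinizations of symmetrizable type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To every symmetrizable generalized Cartan matrix we attach a quantum affinization algebra. We prove that it is a flat deformation of the enveloping algebra of the Moody--Rao--Yokonuma Lie algebra, with a triangular decomposition, a deformed Drinfeld coproduct and a faithful family of vertex representations. The algebra with the usual structure constants is flat if and only if, for all $i\ne j$, one of $a_{ij},a_{ji}$ divides the other, and it then equals ours. In type $A_1^{(1)}$, the algebras of Jing--Nakajima and of Chen--Jing--Kong--Tan coincide.
\end{abstract}
\maketitle

\section{Introduction}

Let $A=(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix, and let $d_i$ be positive integers such that $b_{ij}=d_ia_{ij}$ is symmetric. The presentation of toroidal Lie algebras due to Moody--Rao--Yokonuma \cite{MRY} makes sense for any such $A$ and defines a Lie algebra $\ft=\ft(A)$. Quantizations by Drinfeld currents were proposed by Ginzburg--Kapranov--Vasserot \cite{GKV} for affine $A$, by Jing \cite{J} and Nakajima \cite{Na} for symmetric $A$, and by Hernandez \cite{He1} in general. They differ in the relation between adjacent nodes. Put
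\begin{align}
x_{ij}^\pm(z,w)&=(z-q^{\pm b_{ij}}w)x_i^\pm(z)x_j^\pm(w)-(q^{\pm b_{ij}}z-w)x_j^\pm(w)x_i^\pm(z),\label{xij}\\
P_{ij}(z,w)&=\prod_{k=1}^{m-1}(z-q^{d_i(m-2k)}w),\qquad m=-a_{ij}\ge1 .\label{Pij}
\end{align}
Hernandez imposes $x^\pm_{ij}=0$. His algebra has a triangular decomposition \cite{He1} and a Drinfeld coproduct \cite{CJKT2,Da}, but it specializes to a proper quotient of $\ft$ when $a_{ij},a_{ji}\le-2$ for some $i,j$. Jing and Nakajima impose only $P_{ij}x_{ij}^\pm=0$, which gives the right classical limit. For $A=A_1^{(1)}$, Chen, Jing, Kong and Tan \cite{CJKT} added to this the relation
\begin{equation}\label{cubic}
[x_i^\pm(z_1),x_{ij}^\pm(z_2,w)]=0 .
\end{equation}
They showed that the resulting ``middle'' algebra specializes to $\ft$ and has a triangular decomposition, a Drinfeld coproduct and a vertex representation.

A correct classical limit does not rule out $\hbar$-torsion, and flatness is not addressed in \cite{CJKT}. Enriquez \cite{E} proved flatness of the positive half in finite type and computed its classical limit in untwisted affine type. Guay--Regelskis--Wendlandt \cite{GRW} proved a PBW theorem for simply-laced affine Yangians. Over a field, Negu\c t \cite{Ne1,Ne2} describes the quotient by the radical of the Hopf pairing through shuffle algebras. Recently Jindal--Negu\c t \cite{JN} and Muthiah--Weekes \cite{MW} attached to any quiver an integral shuffle algebra whose size is governed by Kac polynomials; their algebras are not defined by Drinfeld's relations. For indefinite $A$, even the size of $\ft$ appears to have been unknown (cf.\ \cite[\S1.1]{CJKT2}).

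Our aim is to solve the quantization problem for all $A$. We consider two algebras with classical limit $U(\ft)$. The algebra $\Us$ has Drinfeld's usual structure constants, and the algebra $\U$ has slightly modified ones. In neither do we impose a relation on $x_{ij}^\pm$ for $i\neq j$. They are equal under the condition
\begin{equation}\tag{D}
\text{for all $i\ne j$, one of $a_{ij}$, $a_{ji}$ divides the other,}
\end{equation}
which holds whenever $A$ is symmetric, finite or affine.

\begin{thm}\label{main}
Let $A$ be any symmetrizable generalized Cartan matrix.
\begin{enumerate}
\item $\U$ is topologically free over $\C[[\hbar]]$, and $\U/\hbar\U\cong U(\ft)$.
\item $\U$ has a triangular decomposition, a deformed Drinfeld coproduct and a faithful family of vertex representations.
\item $\Us$ is topologically free if and only if \textup{(D)} holds. When \textup{(D)} fails, no other choice of Serre-type relations gives a topologically free deformation of $U(\ft)$.
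\item The relations $P_{ij}x^\pm_{ij}=0$ hold in $\Us$. For $A=A_1^{(1)}$ so does \eqref{cubic}, and hence the algebra of \cite{CJKT} is the algebra of Jing and Nakajima.
\end{enumerate}
\end{thm}

The algebras are defined in Section 2. In Section 3 we construct vertex representations in all types (see Theorem \ref{thm:vr}). In Section 4 we show that their classical limits are faithful and deduce flatness (see Theorem \ref{thm:flat}). For symmetric $A$ we also find that the root multiplicities of $\ft$ are the values at $1$ of Kac polynomials. Section 5 treats the coproduct and the triangular decomposition, and Section 6 proves (3) and (4).

The strategy of deducing flatness from a faithful vertex representation is that of \cite{GRW}. There the Lie algebra is known explicitly. Here it is not, and we control it by the filtration of Feigin--Stoyanovsky \cite{FS} (see also \cite{Ge}); similar filtrations appear in \cite{JN}. We claim no priority for (1) in finite type, or in untwisted affine types other than $A_1^{(1)}$. We do not discuss the completions needed for an antipode.

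All $\C[[\hbar]]$-algebras below are $\hbar$-adically complete and separated, and presentations are topological. Flat means topologically free, that is, complete, separated and torsion-free. A bar denotes reduction modulo $\hbar$. We write $q=e^\hbar$, $q_i=q^{d_i}$, $\delta(z)=\sum_{n\in\Z}z^n$, and use the usual quantum numbers $[n]_q$ and $\binom nr_q$. For an indeterminate $t$ we set $\{k\}=t^k-t^{-k}$.

\section{Quantum affinization algebras of symmetrizable type}

Let $d_{ij}=\gcd(d_i,d_j)$ and $l_{ij}=\lcm(d_i,d_j)$. Note that $l_{ij}$ divides $b_{ij}$. Define Laurent polynomials
\[
\gamma_{ij}(t)=\{b_{ij}\}\frac{\{d_i\}\{d_j\}}{\{d_{ij}\}\{l_{ij}\}},\qquad \gamma^{\mathrm{st}}_{ij}(t)=\{b_{ij}\}.
\]
Both are symmetric in $i,j$, change sign under $t\mapsto t^{-1}$, and have derivative $2b_{ij}$ at $t=1$. They agree for $i=j$, and for all $i,j$ under (D).

\begin{de}\label{def}
The algebra $\U$ is generated by $c$, $h_{i,n}$, $x_{i,n}^\pm$ ($i\in I$, $n\in\Z$). With
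\[
x_i^\pm(z)=\sum_{n\in\Z}x^\pm_{i,n}z^{-n},\qquad
\phi_i^\pm(z)=q_i^{\pm h_{i,0}}\exp\Big(\pm(q_i-q_i^{-1})\sum_{n>0}h_{i,\pm n}z^{\mp n}\Big),
\]
its relations are the following, where $m\ne0$:
\begin{align*}
&\text{(R1)}\quad c\text{ is central},\quad [h_{i,0},h_{j,n}]=0,\quad
[h_{i,m},h_{j,n}]=\delta_{m+n,0}\frac{\gamma_{ij}(q^m)(q^{mc}-q^{-mc})}{m(q_i-q_i^{-1})(q_j-q_j^{-1})},\\
&\text{(R2)}\quad [h_{i,0},x_{j,n}^\pm]=\pm a_{ij}x_{j,n}^\pm,\quad
[h_{i,m},x_{j,n}^\pm]=\pm\frac{\gamma_{ij}(q^m)}{m(q_i-q_i^{-1})}q^{\mp|m|c/2}x_{j,m+n}^\pm,\\
&\text{(R3)}\quad [x_i^+(z),x_j^-(w)]=\frac{\delta_{ij}}{q_i-q_i^{-1}}
\big(\phi_i^+(zq^{-c/2})\delta(q^cw/z)-\phi_i^-(zq^{c/2})\delta(q^{-c}w/z)\big),\\
&\text{(R4)}\quad (z-q_i^{\pm2}w)x_i^\pm(z)x_i^\pm(w)=(q_i^{\pm2}z-w)x_i^\pm(w)x_i^\pm(z),\\
&\text{(R5)}\quad \sum_{\pi\in S_p}\sum_{r=0}^p(-1)^r\binom pr_{q_i}
x_i^\pm(z_{\pi(1)})\cdots x_i^\pm(z_{\pi(r)})x_j^\pm(w)x_i^\pm(z_{\pi(r+1)})\cdots x_i^\pm(z_{\pi(p)})=0.
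\end{align*}
In (R5), $i\neq j$ and $p=1-a_{ij}$. The algebra $\Us$ is defined in the same way with $\gamma_{ij}^{\mathrm{st}}$ in place of $\gamma_{ij}$.
\end{de}

\begin{rem}
Put $g_{ij}(x)=q^{b_{ij}}\exp\big(\sum_{n>0}\gamma_{ij}(q^n)x^n/n\big)$. Then (R2) gives
\begin{equation}\label{phix}
\begin{split}
\phi_i^+(z)x_j^\pm(w)&=g_{ij}(q^{\mp c/2}w/z)^{\pm1}x_j^\pm(w)\phi_i^+(z),\\
\phi_i^-(z)x_j^\pm(w)&=g_{ij}(q^{\mp c/2}z/w)^{\mp1}x_j^\pm(w)\phi_i^-(z).
\end{split}
\end{equation}
For $\Us$ one has $g_{ij}(x)=(q^{b_{ij}}-x)/(1-q^{b_{ij}}x)$. So for $A_1^{(1)}$ with $d_i=1$, our relations are (Q1)--(Q6) and (Q9) of \cite{CJKT}, where (Q1)--(Q4) are read, as usual, as commutation relations for the $h_{i,n}$. Up to normalization, $\gamma_{ij}/\{d_i\}$ is a specialization of the deformed Cartan matrix of Kimura--Pestun \cite{KP}. That matrix is compared with the usual one in \cite[\S3.1]{FM}.
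\end{rem}

Both algebras have a $\C$-linear anti-involution $\Omega$ given by $\hbar\mapsto-\hbar$, $c\mapsto c$, $h_{i,n}\mapsto h_{i,-n}$ and $x^\pm_{i,n}\mapsto x^\mp_{i,-n}$.

Let $\ft$ be the Lie algebra generated by a central element $c$ and elements $h_{i,n},e^\pm_{i,n}$, subject to
\begin{gather*}
[h_{i,m},h_{j,n}]=m\delta_{m+n,0}\,a_{ij}c/d_j,\qquad [h_{i,m},e^\pm_{j,n}]=\pm a_{ij}e^\pm_{j,m+n},\\
[e^+_{i,m},e^-_{j,n}]=\delta_{ij}(h_{i,m+n}+m\delta_{m+n,0}\,c/d_i),\qquad [e^\pm_{i,m},e^\pm_{i,n}]=0,\\
\ad e_i^\pm(z_1)\cdots\ad e_i^\pm(z_{1-a_{ij}})\,e_j^\pm(w)=0\qquad(i\ne j).
\end{gather*}
These are the reductions of (R1)--(R5). Indeed, (R4) reduces to the statement that $[e^\pm_{i,m},e^\pm_{i,n}]$ depends only on $m+n$, and skew-symmetry then makes it zero. Hence
\begin{equation}\label{limit}
\U/\hbar\U\cong U(\ft)\cong\Us/\hbar\Us .
\end{equation}

The algebra $\ft$ is graded by $Q\times\Z$, where $Q=\bigoplus_i\Z\alpha_i$ and $e^\pm_{i,n}$ has weight $\pm\alpha_i$ and degree $n$. One has $\ft=\ft^-\oplus\ft^0\oplus\ft^+$, where $\ft^\pm$ is generated by the $e^\pm_{i,n}$ and $\ft^0$ is spanned by $c$ and the $h_{i,n}$. The triple $e^\pm_{i,0},h_{i,0}$ acts locally finitely on $U(\ft)$ by the adjoint action. Let $T_i$ be the automorphism with $e^\pm_{i,n}\mapsto e^\pm_{i,n\pm1}$ and $h_{i,0}\mapsto h_{i,0}+c/d_i$ that fixes the other generators.

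\begin{lem}\label{nak}
Let $f:M\to N$ be a map of $\C[[\hbar]]$-modules, with $M$ separated and $N$ torsion-free. If $\bar f$ is injective, then so is $f$.
\end{lem}
\begin{proof}
A nonzero element of $M$ has the form $\hbar^ny$ with $\bar y\ne0$. Then $f(y)\neq0$, so $\hbar^nf(y)\ne0$.
\end{proof}

The next lemma adapts a classical $\fsl_2$ argument (cf.\ \cite[Ch.~3]{Kac}). It replaces all combinatorial checks of the Serre relations. Let $\B$ be a flat algebra containing elements that satisfy (R1)--(R3), for either choice of $\gamma$. Call $\B$ \emph{integrable} if, for each $i$, the adjoint $\fsl_2$-module $\B/\hbar\B$ of the triple $\bar x^\pm_{i,0},\bar h_{i,0}$ embeds in a direct product of finite-dimensional modules.

\begin{lem}\label{serre}
Let $\B$ be integrable.
\begin{enumerate}
\item If $y\in\B$ satisfies $[x^\mp_{i,0},y]=0$ and $[h_{i,0},y]=\pm ky$ with $k>0$, then $y=0$.
\item The relations \textup{(R5)} hold in $\B$.
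\end{enumerate}
\end{lem}
\begin{proof}
(1) If $y\neq0$, divide it by a power of $\hbar$ so that $\bar y\ne0$. Some projection of $\bar y$ is then a lowest weight vector of positive weight, or a highest weight vector of negative weight, in a finite-dimensional module. This is impossible.

(2) For a symmetric Laurent polynomial $f(z_1,\dots,z_p)$, let $S(f,n)$ be the constant term of $fw^n$ times the left side of (R5). Then $S(1,n)$ is a multiple of the Drinfeld--Jimbo Serre element in $x^\pm_{i,0}$ and $x^\pm_{j,n}$. We have $[x^\mp_{i,0},x^\pm_{j,n}]=0$ and $[x^+_{i,0},x^-_{i,0}]=[h_{i,0}]_{q_i}$, so the standard computation \cite[Ch.~4]{Ja} shows that $S(1,n)$ commutes with $x^\mp_{i,0}$. Its weight is $\pm(2-a_{ij})$, so it vanishes by (1).

By (R2), for $k\ne0$ the commutator $[h_{i,k},S(f,n)]$ is a unit times $S(f\sum_az_a^k,n)$ plus a multiple of $S(f,n+k)$. The power sums generate all symmetric Laurent polynomials, so every $S(f,n)$ vanishes.
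\end{proof}

\section{Vertex representations of $\U$}

Let $K\ge0$ be an integer divisible by all the $d_i$. A \emph{segment of colour $i$} is an interval
\[
\sigma=[\sigma_-,\sigma_+]=[(s-1)d_i,sd_i],\qquad 1\le s\le K/d_i .
\]
Segments of different colours count as distinct, and $\Sigma$ is the set of all segments. In this section $\sigma$ always has colour $i$ and $\tau$ has colour $j$. Put $\hat\sigma=\sigma_-+\sigma_+$, and let
\[
(\sigma|\tau)=\frac{b_{ij}}{d_id_j}\,|\sigma\cap\tau| ,
\]
where $|\cdot|$ is the length. This is an integer because $d_{ij}$ divides $|\sigma\cap\tau|$. For $i=j$ it equals $2\delta_{\sigma\tau}$.

We use step functions on $[0,K]$ with values in $\C[t^{\pm1}]$. Their integral is defined by linearity from $\int1_{[a,b]}=t^{2b}-t^{2a}$. Let $\kappa_{ij}=\gamma_{ij}/(\{d_i\}\{d_j\})$. If $\sigma\cap\tau=[a,b]$, then
\begin{equation}\label{gram}
M_{\sigma\tau}(t):=\kappa_{ij}\int1_\sigma1_\tau=\frac{\{b_{ij}\}}{\{l_{ij}\}}\,\frac{\{b-a\}}{\{d_{ij}\}}\,t^{a+b},
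\end{equation}
and $M_{\sigma\tau}=0$ for disjoint segments. Thus $M_{\sigma\tau}$ is a Laurent polynomial with $M_{\sigma\tau}(1)=(\sigma|\tau)$.

Let $\C\{\Sigma\}$ be the algebra generated by invertible elements $\epsilon_\sigma$ with $\epsilon_\sigma\epsilon_\tau=(-1)^{(\sigma|\tau)}\epsilon_\tau\epsilon_\sigma$. Define
\[
\bar V_K=\bigoplus_{\nu\in\Z^\Sigma}\C[y_{\sigma,n},y'_{\sigma,n}\mid\sigma\in\Sigma,\ n>0]\ot\C\{\Sigma\}\,v_\nu,\qquad V_K=\bar V_K[[\hbar]].
\]
Let $\partial_\sigma$ be the operator that commutes with the variables and satisfies $\partial_\sigma v_\nu=\nu_\sigma v_\nu$ and $[\partial_\sigma,\epsilon_\tau]=(\sigma|\tau)\epsilon_\tau$. Write $\partial_{<\sigma}$ (resp.\ $\partial_{>\sigma}$) for the sum of these operators over the segments of colour $i$ to the left (resp.\ right) of $\sigma$. For $n>0$ set
\[
p_\sigma(-n)=y_{\sigma,n},\qquad
p_\sigma(n)=\frac{\partial}{\partial y'_{\sigma,n}}+n\sum_{\tau\in\Sigma} M_{\sigma\tau}(q^n)\frac{\partial}{\partial y_{\tau,n}} .
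\]

For a step function $f$ that is constant on the segments of colour $i$, put
\[
p_i(f,\pm n)=\sum_\sigma f(\sigma)|_{t=q^n}\,p_\sigma(\pm n),\qquad
E_i^\pm(f,z)=\exp\Big(\mp\sum_{n>0}p_i(f,\pm n)\frac{z^{\mp n}}n\Big).
\]
Then $[p_i(f,n),p_j(f',-n)]=nN(q^n)$, where $N=\kappa_{ij}\int ff'=\sum_kN_kt^k$. Consequently
\begin{equation}\label{contr}
E_i^+(f,z)E_j^-(f',w)=\Pi_N(w/z)\,E_j^-(f',w)E_i^+(f,z),\qquad \Pi_N(x)=\prod_k(1-q^kx)^{N_k}.
\end{equation}
With
\[
f_\sigma^+=t^{-d_i}1_{[0,\sigma_+]}-t^{d_i}1_{[0,\sigma_-]},\qquad
f_\sigma^-=t^{d_i}1_{[\sigma_-,K]}-t^{-d_i}1_{[\sigma_+,K]},
\]
we introduce the vertex operators
\begin{align*}
X^+_\sigma(z)&=E_i^-(f_\sigma^+,z)\,E_i^+(t^{-\hat\sigma}1_\sigma,z)\,\epsilon_\sigma\,(q^{\sigma_-}z)^{1+\partial_\sigma}\,q_i^{-\partial_{<\sigma}},\\
X^-_\sigma(z)&=E_i^-(-t^{K-\hat\sigma}1_\sigma,z)\,E_i^+(-t^{-K}f_\sigma^-,z)\,\epsilon_\sigma^{-1}\,(q^{K-\sigma_+}z)^{1-\partial_\sigma}\,q_i^{\partial_{>\sigma}} .
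\end{align*}
For a single colour, these are the summands of the iterated Drinfeld coproduct of the level one operators of Frenkel--Jing \cite{FJ}. The new ingredient is the coupling \eqref{gram} of different colours through the overlap of segments. Normal ordering moves the factors $E^+$ to the right of the $E^-$, and the $\partial$'s to the right of the $\epsilon$'s.

\begin{thm}\label{thm:vr}
The assignments $c\mapsto K$ and
\[
x_i^\pm(z)\mapsto\sum_\sigma X_\sigma^\pm(z),\qquad h_{i,0}\mapsto\sum_\sigma\partial_\sigma,\qquad
h_{i,\pm n}\mapsto\frac{[n]_{q_i}}{n}\,q^{-nK/2}p_i(1,\pm n)\quad(n>0),
\]
with $\sigma$ running over the segments of colour $i$, make $V_K$ a $\U$-module.
\end{thm}

We check the relations in three lemmas.

\begin{lem}\label{v1}
The relations \textup{(R1)} and \textup{(R2)} hold on $V_K$.
\end{lem}
\begin{proof}
(R1) follows from $\int1=t^K\{K\}$. The relation for $h_{i,0}$ in (R2) follows from $\sum_\sigma(\sigma|\tau)=a_{ij}$. For $n>0$ we have
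\[
[p_i(1,\pm n),E_j^\mp(f,w)]=w^{\pm n}\Big(\kappa_{ij}\int f\Big)\Big|_{t=q^n}E_j^\mp(f,w).
\]
Both step functions occurring in $X^+_\tau$ have integral $\{d_j\}$, and both of those in $X^-_\tau$ have integral $-t^K\{d_j\}$. This gives the rest of (R2).
\end{proof}

\begin{lem}\label{v2}
The relation \textup{(R3)} holds on $V_K$.
\end{lem}
\begin{proof}
We have $f_\tau^-=\sum_a\pm t^{\hat\tau-2a}1_{[a,K]}$ and $1_\tau=\sum_a\pm1_{[a,K]}$ with the same signs, where $a$ runs over the endpoints of $\tau$. Likewise $f^+_\sigma=\sum_b\pm t^{\hat\sigma-2b}1_{[0,b]}$ and $1_\sigma=\sum_b\pm1_{[0,b]}$. Since $t^{-2a-2b}(t^{2b}-t^{2a})=-(t^{-2b}-t^{-2a})$, it follows that
\[
\int f_\tau^-f_\sigma^+=-t^{\hat\sigma+\hat\tau}\Big(\int1_\sigma1_\tau\Big)\Big|_{t\mapsto t^{-1}} .
\]
Put $N(t)=-t^{K-\hat\sigma-\hat\tau}M_{\sigma\tau}(t)$. As $\kappa_{ij}(t^{-1})=-\kappa_{ij}(t)$, the factor \eqref{contr} is $\Pi_{N}(w/z)$ for $X_\sigma^+(z)X_\tau^-(w)$ and $\Pi_{N(t^{-1})}(z/w)$ for $X^-_\tau(w)X^+_\sigma(z)$.

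Suppose that $\sigma\ne\tau$. Set
\[
\rho=\frac{b_{ij}}{d_id_j},\quad \ell=|\sigma\cap\tau|,\quad \ell'=|\tau\cap[0,\sigma_-]|,\quad \ell''=|\sigma\cap[\tau_+,K]|,\quad k=-\rho\ell\ge0 .
\]
If $\ell>0$, then $\sigma\cap\tau=[\tau_-+\ell',\sigma_+-\ell'']$. So by \eqref{gram}, $N$ is in all cases a sum of $k$ powers $t^{\nu_1},\dots,t^{\nu_k}$ with
$\sum_r\nu_r=k(K-\sigma_--\tau_++\ell'-\ell'')$. If $Y$ is the normally ordered product, then
\begin{align*}
X_\sigma^+(z)X_\tau^-(w)&=q^{k\sigma_-+\rho d_i\ell'}\prod_r(z-q^{\nu_r}w)\,Y,\\
X_\tau^-(w)X_\sigma^+(z)&=(-1)^kq^{k(K-\tau_+)+\rho d_j\ell''}\prod_r(w-q^{-\nu_r}z)\,Y.
\end{align*}
The ratio of the two prefactors is $q^{\rho((d_i-\ell)\ell'-(d_j-\ell)\ell'')}$. If $\tau_-<\sigma_-$ and $\tau_+<\sigma_+$, then $\ell'=d_j-\ell$ and $\ell''=d_i-\ell$. Otherwise, either $\ell'=\ell''=0$ or one segment contains the other, and both products in the exponent vanish. Hence $[X^+_\sigma(z),X^-_\tau(w)]=0$.

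Now let $\sigma=\tau$ and put $x=q^{K-\hat\sigma}w/z$. The two products are
\[
\frac{x}{(1-q_ix)(1-q_i^{-1}x)}\,Y\qquad\text{and}\qquad\frac{x^{-1}}{(1-q_ix^{-1})(1-q_i^{-1}x^{-1})}\,Y,
\]
where $Y$ is the normally ordered product of the four exponentials, times $x^{-\partial_\sigma}q_i^{\partial_{>\sigma}-\partial_{<\sigma}}$. Their difference is $(\delta(q_ix)-\delta(q_i^{-1}x))Y/(q_i-q_i^{-1})$. The two delta functions are supported at $w=q^{2\theta-K}z$ with $\theta=\sigma_-$ and $\theta=\sigma_+$ respectively. For both values of $\theta$,
\[
f^+_\sigma-t^{2\theta-\hat\sigma}1_\sigma=-\{d_i\}1_{[0,\theta]},\qquad f^-_\sigma-t^{2\theta-\hat\sigma}1_\sigma=\{d_i\}1_{[\theta,K]} .
\]
So $Y$ specializes to
\[
\Phi_\theta(z)=E_i^-(-\{d_i\}1_{[0,\theta]},z)\,E_i^+(-t^{-2\theta}\{d_i\}1_{[\theta,K]},z)\,q_i^{\partial_{>\theta}-\partial_{<\theta}},
\]
where $\partial_{>\theta}$ and $\partial_{<\theta}$ are the sums over the segments of colour $i$ in $[\theta,K]$ and in $[0,\theta]$. Therefore
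\[
[X^+_\sigma(z),X^-_\sigma(w)]=\frac{\Phi_{\sigma_-}(z)\delta(q^{K-2\sigma_-}w/z)-\Phi_{\sigma_+}(z)\delta(q^{K-2\sigma_+}w/z)}{q_i-q_i^{-1}} .
\]
The sum over $\sigma$ telescopes. Since $\Phi_0(z)=\phi_i^+(zq^{-K/2})$ and $\Phi_K(z)=\phi_i^-(zq^{K/2})$, we obtain (R3).
\end{proof}

\begin{lem}\label{v3}
The relation \textup{(R4)} holds on $V_K$. If $d_i=d_j$ and $a_{ij}<0$, then $P_{ij}x^\pm_{ij}=0$ on $V_K$.
\end{lem}
\begin{proof}
Assume $d_i=d_j$, allowing $i=j$, and put $a=a_{ij}=-m$ and $p=q_i^{\pm1}$. By \eqref{contr}, $X^\pm_\sigma(z)X^\pm_\tau(w)$ is its normally ordered product times
\[
\begin{cases}
C\,(p^az-w)/(z-p^aw)&\text{if $\sigma$ is to the left of $\tau$},\\
C&\text{if $\sigma$ is to the right of $\tau$},\\
C'(z-w)(z-p^{-2}w)&\text{if $\sigma=\tau$},\\
C'\prod_{k=1}^m(z-p^{m-2k}w)^{-1}&\text{if $i\ne j$ and the intervals coincide}.
\end{cases}
\]
Here $(C,C')=(p^{-a},q^{a\sigma_-})$ for the sign $+$, and $(C,C')=(1,q^{a(K-\sigma_+)})$ for the sign $-$.

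In the first three cases the contribution of $(\sigma,\tau)$ to \eqref{xij} is zero, by inspection. In the last case the denominator is $P_{ij}(z,w)(z-p^aw)$. The contribution is then killed by $P_{ij}$, because $P_{ij}(w,z)=(-1)^{m-1}P_{ij}(z,w)$ and $\epsilon_\sigma\epsilon_\tau=(-1)^m\epsilon_\tau\epsilon_\sigma$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:vr}:}
Only (R5) remains. At $t=1$ we have $f^\pm_\sigma=1_\sigma$, so the $\bar X^\pm_\sigma$ are ordinary lattice vertex operators. A product $\bar X^\pm_{\sigma(1)}(z_1)\cdots\bar X^\pm_{\sigma(n)}(z_n)$ equals its normally ordered product times
\begin{equation}\label{classical}
\prod_{a<b}(z_a-z_b)^{(\sigma(a)|\sigma(b))}.
\end{equation}
In particular those of one colour and one sign commute.

Take all $\sigma(a)$ equal to $\sigma$, and apply the product to a vector. The exponents in the normally ordered product are bounded below by a constant that does not depend on $n$, while \eqref{classical} has degree $n(n-1)$. So the constant term vanishes for large $n$. Hence $\bar x^\pm_{i,0}$ is locally nilpotent. As $\bar h_{i,0}$ is diagonalizable, $\bar V_K$ is a direct sum of finite-dimensional $\fsl_2$-modules. Therefore $\End V_K=(\End\bar V_K)[[\hbar]]$ is integrable, and Lemma \ref{serre} gives (R5). \qed

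\begin{rem}
If all $d_i=1$ and $K=1$, this is the construction of Jing \cite{J} used in \cite[Theorem 5.1]{CJKT}. The extra data $y'_{\sigma,n}$ and $\nu$ serve only to make the representation faithful.
\end{rem}

\section{Flatness of $\U$}

\begin{thm}\label{thm:flat}
The algebra $U(\ft)$ acts faithfully on $\bigoplus_K\bar V_K$. The algebra $\U$ acts faithfully on $\prod_KV_K$ and is flat. In particular, the ordered monomials in lifts of any ordered basis of $\ft$ form a topological basis of $\U$.
\end{thm}

The main work concerns $\ft^+$, for which we first guess a presentation. Given $i\neq j$, let $\CT_z$ denote the constant term in $z$, and put
\[
E_n=\CT_z\,(z-w)^n\ad e_i(z)\quad(n\geq0),\qquad \mathbf E_{r,k}=\sum_{n_1+\dots+n_r=k}E_{n_1}\cdots E_{n_r}.
\]
Let $\fn=\fn(A)$ be the Lie algebra generated by the coefficients of $e_i(z)=\sum_n e_{i,n}z^{-n}$, subject to
\begin{align*}
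&\text{(N1)}\quad[e_i(z),e_i(w)]=0,\\
&\text{(N2)}\quad(z-w)^{-a_{ij}}[e_i(z),e_j(w)]=0\qquad(i\ne j),\\
&\text{(N3)}\quad\mathbf E_{r,k}\,e_j(w)=0\qquad(i\neq j,\ r\ge1,\ k\ge0,\ r+k>-a_{ij}).
\end{align*}
The case $r=1$ of (N3) follows from (N2). The next lemma is a form of Garland's identities \cite{Ga}.

\begin{lem}\label{garland}
The relations \textup{(N2)} and \textup{(N3)} for the pair $(i,j)$ hold in $\ft^+$. They follow from those defining relations of $\ft$ that involve only $c,h_{i,n},e^\pm_{i,n},e^+_{j,n}$ and are at most linear in the $e^+_{j,n}$.
\end{lem}
\begin{proof}
Define $F_n$ and $H_n$ like $E_n$, using $e_i^-(z)$ and $\sum_nh_{i,n}z^{-n}$. These operators act on $\ft[[w^{\pm1}]]$ and satisfy
\[
[F_1,E_n]=-H_{n+1},\qquad [H_n,E_{n'}]=2E_{n+n'},\qquad [E_n,E_{n'}]=0 .
\]
The series $v=e_j^+(w)$ is killed by $F_1$ and by $H_n$ for $n>0$. Hence
\[
F_1E_{n_1}\cdots E_{n_r}v=-2\sum_{a<b}E_{n_a+n_b+1}\prod_{s\ne a,b}E_{n_s}v .
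\]
Summing over $n_1+\dots+n_r=k$ gives $F_1\mathbf E_{r,k}v=-r(k+1)\mathbf E_{r-1,k+1}v$ for $r\ge2$. The Serre relation gives $\mathbf E_{p,0}v=0$ for $p>-a_{ij}$, so (N3) follows by descending induction on $r$.

In particular $E_{-a_{ij}}v=0$. Applying $\ad h_{i,k}$ shows that $\CT_z\,z^k(z-w)^{-a_{ij}}[e^+_i(z),e^+_j(w)]=0$ for every $k\in\Z$. This is (N2).
\end{proof}

Thus $\fn$ maps onto $\ft^+$ and acts on each $\bar V_K$. For $N\in\Z$, let $\fp_N\subset\fn$ be the subalgebra generated by the $e_{i,n}$ with $n\ge N$. Let $W_N=U(\fn)/U(\fn)\fp_N$, with cyclic vector $\one$. By the locality relations (N1) and (N2), the property that $e_i(z)v\in W_N((z))$ for all $i$ passes from $v$ to $e_{j,n}v$. So it holds for all $v\in W_N$.

Fix $N$, a total order on $I$, and a weight $\beta=\alpha_{i_1}+\dots+\alpha_{i_n}$ with $i_1\le\dots\le i_n$. Give the variable $z_a$ the colour $i_a$. Let $\mathcal C$ be the graded dual of $(W_N)_\beta$, and put
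\[
D=\prod_{a<b,\ i_a\ne i_b}(z_a-z_b)^{-a_{i_ai_b}} .
\]
For $\xi\in\mathcal C$, the series $D\cdot\xi(e_{i_1}(z_1)\cdots e_{i_n}(z_n)\one)$ does not depend on the order of the currents. Its exponents are therefore at least $1-N$ in every variable, and it has finitely many homogeneous components. Hence, for each order of the currents, $\xi(e_{i_1}(z_1)\cdots e_{i_n}(z_n)\one)$ is the corresponding expansion of one rational function
\[
F_\xi=(z_1\cdots z_n)^{1-N}f/D .
\]
Here $f$ is a polynomial, symmetric in the variables of each colour. The map $\xi\mapsto F_\xi$ is injective.

\begin{lem}\label{poles}
Let $w$ be a variable of colour $j$. If any $r$ variables of colour $i\ne j$ are set equal to $z$, then $F_\xi$ has a pole of order at most $-a_{ij}$ along $z=w$.
\end{lem}
\begin{proof}
Rename these variables $z_1,\dots,z_r$ and put $\zeta_a=z_a-w$. Expand
\[
F_\xi/(z_1\cdots z_r)=\sum_{k\in\Z^r}G_k\,\zeta_1^{k_1}\cdots\zeta_r^{k_r},
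\]
with $G_k$ rational in the other variables. The $k_a$ are bounded below.

Commuting a current with $e_j(w)$ takes the difference of two expansions of $F_\xi$. So applying $E_n$ in the variable $z_a$ amounts to taking the residue of $\zeta_a^nF_\xi/z_a$ at $z_a=w$. Use (N3) for the variables in a nonempty subset $T\subset\{1,\dots,r\}$, and then expand in the other $\zeta_a$. We find that $\sum G_k=0$, where the $k_a$ with $a\notin T$ are fixed, and the $k_a$ with $a\in T$ run over all negative integers with a fixed sum less than $a_{ij}$.

Now set all $\zeta_a=\zeta$. The coefficient of $\zeta^s$ is the finite sum of the $G_k$ with $\sum_ak_a=s$. Group its terms according to $T=\{a\mid k_a<0\}$ and $(k_a)_{a\notin T}$. If $s<a_{ij}$, every group sums to zero.
\end{proof}

Let $\lambda=(\lambda^i)_{i\in I}$ be a family of partitions with $|\lambda|:=\sum_i|\lambda^i|\alpha_i=\beta$. Write $\mu>\lambda$ if $\mu^i$ is lexicographically larger than $\lambda^i$ at the first colour where they differ. Let $\varphi_\lambda$ be the specialization that divides the variables of each colour $i$ into groups of sizes $\lambda^i_a$ and sets those in the $a$-th group equal to $w_{ia}$. Put
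\[
(r,s)_{ij}=\frac{b_{ij}}{d_id_j}\min(rd_i,sd_j),\qquad
\Theta_\lambda=\prod_{(i,a)}w_{ia}^{(1-N)\lambda^i_a}\prod_{(i,a)<(j,b)}(w_{ia}-w_{jb})^{(\lambda^i_a,\lambda^j_b)_{ij}},
\]
where pairs are ordered lexicographically. Thus $(r,s)_{ii}=2\min(r,s)$, and $(r,s)_{ij}=-\min(r|a_{ji}|,s|a_{ij}|)$ for $i\ne j$. Let $R_\lambda$ be the ring of polynomials in the $w_{ia}$ that are invariant under permutations of equal parts of the same colour.

\begin{lem}\label{upper}
If $\varphi_\mu F_\xi=0$ for all $\mu>\lambda$, then $\varphi_\lambda F_\xi\in\Theta_\lambda R_\lambda$.
\end{lem}
\begin{proof}
Let $i\ne j$. Merge the group $(i,a)$ first and apply Lemma \ref{poles} to each variable of the group $(j,b)$. This bounds the pole order along $w_{ia}=w_{jb}$ by $\lambda^j_b|a_{ij}|$. Exchanging the roles gives the bound $\lambda^i_a|a_{ji}|$.

For two groups $a<b$ of one colour $i$ we argue as in \cite{FS}. Specialize in $f$ all groups except $(i,b)$, and let $z$ be a variable of that group. Setting $z=w_{ia}$ gives $\varphi_\mu f$, where $\mu$ is obtained by replacing the parts $\lambda^i_a,\lambda^i_b$ with $\lambda^i_a+1,1,\dots,1$. As $\mu>\lambda$, the result is zero. By the symmetry of $f$, the $z$-derivative at $z=w_{ia}$ is $(\lambda^i_a+1)^{-1}$ times the $w_{ia}$-derivative of $\varphi_\mu f$, so it is zero too. Each of the $\lambda^i_b$ variables thus contributes a double zero, and $(w_{ia}-w_{ib})^{2\lambda^i_b}$ divides $\varphi_\lambda f$.

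Hence $\varphi_\lambda F_\xi/\Theta_\lambda$ is a polynomial. It lies in $R_\lambda$, since numerator and denominator are both invariant.
\end{proof}

Let $v\in\bar V_K$ be the vector $v_\nu$ with all $\nu_\sigma=-N$. It is killed by $\fp_N$, so $\one\mapsto v$ defines a module map $W_N\to\bar V_K$. By a \emph{matrix coefficient} we mean the pullback to $(W_N)_\beta$ of a finite combination of coordinate functionals on some $\bar V_K$.

\begin{lem}\label{lower}
For every $P\in R_\lambda$ there is a matrix coefficient $\xi\in\mathcal C$ such that $\varphi_\lambda F_\xi=\Theta_\lambda P$ and $\varphi_\mu F_\xi=0$ for all $\mu>\lambda$.
\end{lem}
\begin{proof}
Take $K\geq d_i\lambda^i_1$ for all $i$. By \eqref{classical}, $e_{i_1}(z_1)\cdots e_{i_n}(z_n)v$ equals
\[
(z_1\cdots z_n)^{1-N}\sum\ \prod_{a<b}(z_a-z_b)^{(\sigma(a)|\sigma(b))}\exp\Big(\sum_{a}\sum_{k>0}y_{\sigma(a),k}\frac{z_a^k}k\Big)\epsilon_{\sigma(1)}\cdots\epsilon_{\sigma(n)}v ,
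\]
summed over all ways to assign to each $z_a$ a segment $\sigma(a)$ of its colour.

Keep the terms in which the $s$-th segment of colour $i$ is used $n_{is}=\#\{a\mid\lambda^i_a\geq s\}$ times, for all $i$ and $s$. These terms have the same $\epsilon$-factor, because the $\epsilon_\sigma$ of one colour commute. By extracting coefficients in the $y_{\sigma,k}$, we may replace the exponential with any polynomial $G$ in the power sums $\sum_{\sigma(a)=\sigma}z_a^k$. This defines $\xi\in\mathcal C$.

Since $(\sigma|\sigma)=2$, a term survives $\varphi_\mu$ only if the variables of each group lie in distinct segments. Then for all $i$ and $k$,
\[
\mu_1^i+\dots+\mu^i_k\le\sum_s\min(k,n_{is})=\lambda^i_1+\dots+\lambda^i_k ,
\]
which excludes $\mu>\lambda$. For $\mu=\lambda$, equality for all $k$ forces the group $(i,a)$ to occupy the first $\lambda^i_a$ segments of colour $i$.

The sum of $(\sigma|\tau)$ over the first $r$ segments of colour $i$ and the first $s$ segments of colour $j$ is $(r,s)_{ij}$. Hence $\varphi_\lambda F_\xi=\Theta_\lambda\,G\,\prod_{i,a}\lambda^i_a!$, where $G$ is now evaluated on the sums $\sum_{a\le n_{is}}w_{ia}^k$. The differences of these sums for consecutive $s$ are the power sums of the blocks of equal parts, and those generate $R_\lambda$.
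\end{proof}

\begin{prop}\label{nfaith}
The algebra $U(\fn)$ acts faithfully on $\bigoplus_K\bar V_K$. In particular $\fn\cong\ft^+$.
\end{prop}
\begin{proof}
For the smallest $\lambda$ the map $\varphi_\lambda$ is the identity. So Lemmas \ref{upper} and \ref{lower} show, by descending induction on $\lambda$, that the matrix coefficients span $\mathcal C$. An element $y\in U(\fn)$ that kills all the $\bar V_K$ therefore lies in $U(\fn)\fp_N$ for every $N$.

Now $\fp_N$ is contained in the subalgebra spanned by the homogeneous elements whose degree is at least $N$ times their height. Write $y$ in a PBW basis built from a homogeneous basis of $\fn$. For large $N$, none of the finitely many basis elements involved lies in that subalgebra. The PBW theorem then forces $y=0$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:flat}:}
Let $L=\lcm(d_i\mid i\in I)$ and $V=\bar V_L$. Segments in different blocks $[(s-1)L,sL]$ are orthogonal, so $\bar V_{kL}\cong V^{\ot k}$ as $\ft$-modules for all $k\ge0$.

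The kernel of $\ft\to\End V$ is $Q$-graded. It meets $\ft^+$ trivially by Proposition \ref{nfaith}. It meets $\ft^-$ trivially as well, because the substitution
\[
(y,y',\epsilon_\sigma,v_\nu)\mapsto(-y,-y',\epsilon_\sigma^{-1},v_{-\nu})
\]
exchanges $\bar X^+_\sigma$ and $\bar X_\sigma^-$. Finally, $c$ and the $h_{i,n}$ act by linearly independent operators, thanks to the $y'_{\sigma,n}$ and $\nu$. So $\ft$ acts faithfully on $V$.

Let $\mathcal J\subset U(\ft)$ be the annihilator of $\bigoplus_{k\geq0}V^{\ot k}$. It is killed by the counit, and $\Delta(\mathcal J)\subset\mathcal J\ot U(\ft)+U(\ft)\ot\mathcal J$. Suppose that $y\in\mathcal J$ is nonzero and of minimal PBW degree $r$. Both tensor factors of $\Delta(y)-y\ot1-1\ot y$ have PBW degree less than $r$, and this element vanishes modulo $\mathcal J$. By minimality it is zero. So $y$ is primitive and lies in $\ft$, a contradiction. Thus $\mathcal J=0$.

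By \eqref{limit} and Lemma \ref{nak}, the map $\U\to\prod_K\End V_K$ is injective. Hence $\U$ is torsion-free, and the last assertion follows from the PBW theorem for $\ft$. \qed

\medskip
The proof also determines the size of $\ft$. Lemmas \ref{upper} and \ref{lower} filter $\mathcal C$ with quotients $\Theta_\lambda R_\lambda$. Taking $N=0$ gives
\begin{equation}\label{char}
\sum_{\beta,k}\dim(W_0)_{\beta,-k}\,x^\beta t^k=\sum_\lambda
\frac{x^{|\lambda|}\,t^{\frac12\sum_{(i,a),(j,b)}(\lambda^i_a,\lambda^j_b)_{ij}}}{\prod_{i,r}(1-t)(1-t^2)\cdots(1-t^{m_r(\lambda^i)})},
\end{equation}
where $m_r(\lambda^i)$ is the number of parts equal to $r$.

\begin{coro}
Let $A$ be symmetric, and let $A_\beta$ be the Kac polynomial in dimension $\beta>0$ of a quiver with Cartan matrix $A$. Then $\dim\ft_{\beta,n}=A_\beta(1)$ for all $n\in\Z$.
\end{coro}
\begin{proof}
Here $(r,s)_{ij}=a_{ij}\min(r,s)$. Hua's formula \cite[Theorem 4.9]{Hua}, in the form recalled in \cite[\S1]{MW}, says that the right side of \eqref{char} is the plethystic exponential of
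\[
\frac t{1-t}\sum_{\beta>0}A_\beta(t^{-1})x^\beta .
\]
By the PBW theorem, this last series is the character of $\fn/\fp_0$. For $k>0$, its coefficient of $x^\beta t^k$ is $A_\beta(1)$, and $\fp_0$ is zero in degree $-k$. So the claim holds for $n<0$. The automorphisms $T_i$ extend it to all $n$.
\end{proof}

\section{Coproduct and triangular decomposition of $\U$}

Let $u$ be a formal variable, and let $\B=\varprojlim_n\big((\U\ot\U)/\hbar^n\big)((u))$. This algebra is flat by Theorem \ref{thm:flat}. Write $c_1=c\ot1$ and $c_2=1\ot c$. The formulas below are those of the deformed Drinfeld coproduct of \cite{He2} and \cite[Theorem 4.1]{CJKT}.

\begin{thm}\label{thm:cop}
There is a unique homomorphism $\Delta_u:\U\to\B$ with $\Delta_u(c)=c_1+c_2$ and
\begin{align*}
\Delta_u(\phi_i^\pm(z))&=\phi_i^\pm(zq^{\pm c_2/2})\ot\phi_i^\pm(zu^{-1}q^{\mp c_1/2}),\\
\Delta_u(x_i^+(z))&=x_i^+(z)\ot1+\phi_i^-(zq^{c_1/2})\ot x_i^+(zu^{-1}q^{c_1}),\\
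\Delta_u(x_i^-(z))&=1\ot x_i^-(zu^{-1})+x_i^-(zq^{c_2})\ot\phi_i^+(zu^{-1}q^{c_2/2}).
\end{align*}
It satisfies $(\mathrm{Id}\ot\Delta_v)\Delta_u=(\Delta_u\ot\mathrm{Id})\Delta_{uv}$. If $\varepsilon$ is the character that kills all generators, then $(\mathrm{Id}\ot\varepsilon)\Delta_u(y)=y$ and $(\varepsilon\ot\mathrm{Id})\Delta_u(y)=u^ny$ for $y$ of degree $n$.
\end{thm}
\begin{proof}
Compatibility with (R1)--(R4) is the usual computation \cite[Theorem 2.1]{DI}, and it is not affected by our choice of $\gamma_{ij}$. Indeed, (R1) and (R2) are linear in $\gamma_{ij}$, and the relations that involve a single index are those of quantum affine $\fsl_2$. In (R3) with $i\ne j$, the only term to examine is the commutator of the second summands of $\Delta_u(x_i^+(z))$ and $\Delta_u(x^-_j(w))$. By \eqref{phix}, moving the $\phi$'s to the right produces the same factor $g_{ij}(q^{c_1-c_2}z/w)$ in both orders, so this commutator vanishes.

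Modulo $\hbar$, the triple $x^\pm_{i,0},h_{i,0}$ acts on $U(\ft)^{\ot2}((u))$ coefficientwise, through the ordinary coproduct. So $\B$ is integrable, and Lemma \ref{serre} gives (R5). The remaining identities are immediate on generators.
\end{proof}

Let $\U^\pm$ be the closed subalgebra generated by the $x^\pm_{i,n}$, and let $\mathcal H$ be the closed subalgebra generated by $c$ and the $h_{i,n}$.

\begin{thm}\label{thm:tri}
The algebras $\U^\pm$ and $\mathcal H$ are flat, with classical limits $U(\ft^\pm)$ and $U(\ft^0)$. Multiplication is an isomorphism $\U^-\hot\mathcal H\hot\U^+\to\U$.
\end{thm}
\begin{proof}
Let $\B_{>0}$ be the direct summand of $\B$ in which the second tensor factor has weights of positive height, and set
\[
\mathcal S=\{y\in\U\mid\Delta_u(y)-y\ot1\in\B_{>0}\}.
\]
This is a closed subalgebra containing $\U^+$, and $\mathcal S\cap\hbar\U=\hbar\mathcal S$.

We claim that $\bar y\in U(\ft^+)$ for all $y\in\mathcal S$. Identify $U(\ft)$ with $U(\ft^-\oplus\ft^0)\ot U(\ft^+)$. Let $\pi_-$ and $\pi_+$ be the projections to the two factors given by the counits. Then $(\pi_+\ot\pi_-)\Delta$ is the flip of the two factors, and $\pi_-$ kills all weights of positive height. Reducing the definition of $\mathcal S$ modulo $\hbar$ and putting $u=1$, we get $(\pi_+\ot\pi_-)\Delta(\bar y)=\pi_+(\bar y)\ot1$. This proves the claim.

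Since $\U^+$ maps onto $U(\ft^+)$, it follows that $\mathcal S=\U^++\hbar\mathcal S$. Iterating gives $\mathcal S=\U^+$. Hence $\U^+$ is flat with classical limit $U(\ft^+)$, and $\Omega$ gives the same for $\U^-$.

By (R1), $\mathcal H$ is topologically spanned by the ordered monomials in its generators, and these are independent modulo $\hbar$. Multiplication is now a map of flat modules that is bijective modulo $\hbar$, so it is bijective.
\end{proof}

\begin{rem}
As $\U^+$ is flat and $\ft^+\cong\fn$, the relations (N1)--(N3) lift to $\U^+$. By Lemma \ref{nak}, any such lifts present $\U^+$. So $\U^+$ is defined by relations of weights $2\alpha_i$ and $r\alpha_i+\alpha_j$.
\end{rem}

\section{The standard algebra $\Us$}

We first show that the quadratic relations of Jing and Nakajima are consequences of the other relations.

\begin{prop}\label{quad}
For any $A$ and any $i,j$ with $a_{ij}<0$, one has $P_{ij}(z,w)x^\pm_{ij}(z,w)=0$ in $\Us$.
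\end{prop}
\begin{proof}
By $\Omega$ it is enough to treat the sign $+$. Let $A'$ be the symmetric matrix on the index set $\{i,j\}$ with off-diagonal entries $a_{ij}$, and take $(d_i,d_i)$ as its symmetrizer. The relation holds in $\U(A')$, by Lemma \ref{v3} and Theorem \ref{thm:flat}.

Let $\mathcal A$ be the algebra generated by $c,h_{i,n},x^\pm_{i,n},x^+_{j,n}$, subject to those relations of $\Us$ that involve only these elements and are at most linear in the $x^+_{j,n}$. It maps both to $\Us$ and to $\U(A')$. Grade it by the number of factors $x_j^+$, and let $\mathcal A^1$ be the part of degree one. It suffices to show that $\mathcal A^1\to\U(A')$ is injective.

We have $\mathcal A/\hbar\mathcal A=U(\fa)$, where the Lie algebra $\fa=\bigoplus_{k\geq0}\fa^k$ is defined by the corresponding classical relations. The part $\fa^0$ is spanned by $c,h_{i,n},e^\pm_{i,n}$, so it embeds in $\ft(A')$. The part $\fa^1$ is spanned by the elements $\ad e^+_{i,n_1}\cdots\ad e^+_{i,n_r}e^+_{j,n}$.

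By Lemma \ref{garland}, every relation of $\fn(A')$ that is at most linear in $e_j$ holds in $\fa$. So the part of $\fn(A')$ that is linear in $e_j$ maps onto $\fa^1$. Its composite map to $\ft(A')$ is injective by Proposition \ref{nfaith}, and hence $\fa^1$ embeds in $\ft(A')$.

By the PBW theorem, $\mathcal A^1/\hbar\mathcal A^1\cong U(\fa^0)\ot\fa^1$ embeds in $U(\ft(A'))$. Lemma \ref{nak} completes the proof.
\end{proof}

\begin{thm}\label{thm:sharp}
The algebra $\Us$ is flat if and only if \textup{(D)} holds. If \textup{(D)} fails, there is no flat algebra generated by elements satisfying the standard relations \textup{(R1)--(R4)} whose classical limit is $U(\ft)$, with generators corresponding to generators.
\end{thm}
\begin{proof}
Under (D) we have $\Us=\U$, which is flat. Suppose that neither of $a_{ij},a_{ji}$ divides the other, and that $\U'$ is a flat algebra as in the statement. It is integrable, so by Lemma \ref{serre} it is a quotient of $\Us$.

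Since $x^+_{ij}(z,w)=x^+_{ji}(w,z)$, Proposition \ref{quad} shows that this series is killed by both $P_{ij}(z,w)$ and $P_{ji}(w,z)$. The roots $z/w$ of these polynomials are simple. They are the elements $q^{|b_{ij}|-2s}$ with $0<s<|b_{ij}|$, where $s$ is divisible by $d_i$ for the first and by $d_j$ for the second. So their greatest common divisor $P$ over $\C((\hbar))$ is a product of $g-1$ factors $z-q^kw$, where
\[
g=|b_{ij}|/l_{ij}=\gcd(a_{ij},a_{ji}).
\]
By B\'ezout's identity, a power of $\hbar$ kills $Px^+_{ij}$. Hence $Px_{ij}^+=0$ in $\U'$, and reduction modulo $\hbar$ gives
\[
(z-w)^g[e^+_i(z),e^+_j(w)]=0\quad\text{in }\ft .
\]

On the other hand, let $\sigma$ and $\tau$ be the first segments of colours $i$ and $j$. Then $-(\sigma|\tau)=\min(|a_{ij}|,|a_{ji}|)>g$. By \eqref{classical}, $(z-w)^g[\bar X^+_\sigma(z),\bar X^+_\tau(w)]\neq0$, and no other pair of segments contributes to the component of $\epsilon_\sigma\epsilon_\tau$. This is a contradiction. In view of \eqref{limit}, $\Us$ itself is not flat.
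\end{proof}

If $\min(|a_{ij}|,|a_{ji}|)\le1$ for all $i\ne j$, then Proposition \ref{quad} and (R5) give $x^\pm_{ij}=0$ in $\Us=\U$. So in every affine type other than $A_1^{(1)}$, the algebra $\U$ is the usual quantum toroidal algebra, without derivations. The remaining affine type is the subject of \cite{CJKT}.

\begin{thm}\label{thm:A1}
Let $A=A_1^{(1)}$ and $d_0=d_1=1$. The coefficients of $x^\pm_{01}(z,w)$ are central in $\U$. Consequently the algebra of Jing and Nakajima and the algebra of \cite{CJKT} both equal $\U$, and are flat. The quotient of $\U$ by the relations $x^\pm_{01}=0$ is flat as well.
\end{thm}
\begin{proof}
By $\Omega$ it suffices to consider a coefficient $y$ of $x^+_{01}$. It commutes with all $x^-_{k,n}$, by (R3) and \eqref{phix}; this is \cite[Lemma 3.4]{CJKT}. Proposition \ref{quad} gives $(z-w)x^+_{01}(z,w)=0$. Together with $\gamma_{k0}=-\gamma_{k1}$ and (R2), this shows that $y$ commutes with $\mathcal H$.

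It follows that $[x^+_{k,n},y]$ commutes with $x^-_{k,0}$ and has $h_{k,0}$-weight $2$. The algebra $\U$ is integrable, so this commutator vanishes by Lemma \ref{serre}(1). Thus $y$ is central, and the relations (Q7) and (Q8) of \cite{CJKT} hold in $\U$.

Since $(z-w)x^\pm_{01}=0$, each of the two series has just one distinct coefficient in every degree. The reductions of these coefficients lie in $\ft$. They are not all zero, by \eqref{classical}, and $T_0$ permutes those of each series transitively. So they are nonzero and, having distinct weights or degrees, linearly independent.

Include them in a basis of $\ft$. By Theorem \ref{thm:flat}, the closed ideal generated by these central coefficients is topologically spanned by the ordered monomials that contain at least one of them. The other monomials form a topological basis of the quotient.
\end{proof}

Theorem \ref{main} now follows from \eqref{limit}, Proposition \ref{quad} and Theorems \ref{thm:vr}, \ref{thm:flat}, \ref{thm:cop}, \ref{thm:tri}, \ref{thm:sharp} and \ref{thm:A1}.

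\begin{rem}
In type $A_1^{(1)}$, the first of the two surjections between quantum toroidal algebras considered in \cite{CJKT} is therefore an isomorphism, and the kernel of the second is generated by central elements. For indefinite $A$ with $a_{ij},a_{ji}\le-2$ for some $i,j$, we have not determined when Hernandez's quotient of $\Us$ is flat. That quotient does not specialize to $\ft$.
\end{rem}

\end{document}
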